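\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\R}{\mathbb R}
\numberwithin{equation}{section}

\title[Uniqueness of solitary waves in FPUT lattices]{Uniqueness of solitary waves for Fermi--Pasta--Ulam--Tsingou lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solitary waves of the lattice equation
\[
\ddot r_j=\Phi'(r_{j+1})-2\Phi'(r_j)+\Phi'(r_{j-1})
\]
with a convex potential $\Phi$ and, more generally, localized positive solutions of $u=K*f(u)$ with a log-concave kernel $K$. We prove that each supersonic speed carries at most one positive solitary wave up to translation. This wave is symmetric, has a single crest, and is nondegenerate. An explicit \emph{turning point criterion} decides for which supersonic speeds it exists. No smallness assumption or variational characterization is needed. In particular, the Hertz chain and the cubic, Toda and Lennard-Jones lattices have exactly one solitary wave at every supersonic speed. The proof combines a \emph{touching lemma} in two variables with a version of the \emph{method of moving planes} in which one wave is compared with the mirror image of another.
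\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the uniqueness of solitary waves in the Fermi--Pasta--Ulam--Tsingou (FPUT) lattice
\begin{equation}\label{eq:FPUT}
\ddot r_j=\Phi'(r_{j+1})-2\Phi'(r_j)+\Phi'(r_{j-1}),\qquad j\in\mathbb Z.
\end{equation}
Here $r_j$ is the strain of the $j$-th bond, the potential is normalized by $\Phi(0)=\Phi'(0)=0$, and $c_s:=\Phi''(0)^{1/2}$ is the speed of sound. For convex potentials we determine all positive solitary waves of speed $c>c_s$. Negative waves are covered by replacing $\Phi(r)$ with $\Phi(-r)$.

\medskip

The existence theory for \eqref{eq:FPUT} is well developed; see the survey \cite{Va}. Friesecke and Wattis \cite{FW} obtained solitary waves for superquadratic potentials by constrained minimization. Waves of prescribed speed were constructed in \cite{SW} under a growth condition of Ambrosetti--Rabinowitz type, and in \cite{PR} for saturable forces. Herrmann \cite{H} found even and unimodal profiles for convex potentials. For a chain of beads in Hertzian contact, the solitary wave discovered by Nesterenko \cite{Ne} was shown to exist in \cite{Ma}, and its shape and decay were studied in \cite{EP,SK}.

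\medskip

Much less is known about uniqueness. Near the speed of sound, the waves close to the Korteweg--de Vries soliton are described by Friesecke and Pego \cite{FP} and by Iooss \cite{Io}. At the opposite end, Herrmann and Matthies \cite{HM1,HM2} proved local uniqueness and nondegeneracy in the high-energy limit, for singular potentials of Lennard-Jones type. These results are perturbative. To our knowledge, uniqueness and nondegeneracy at a general speed have remained open, even for the Hertz chain and for the cubic potential; compare the discussions in \cite{HM1,HM3}. For instance, the invertibility of the linearization at a wave of general speed is a hypothesis in \cite{FH}. The obstacle is that the profile equation contains both advanced and delayed terms, so that no phase plane is available.

\medskip

Let $r_j(t)=u(j-ct)$, where $u$ vanishes at infinity. Then $c^2u''=\Lambda''*\Phi'(u)$ with $\Lambda(x):=(1-|x|)_+$. Since an affine function vanishing at infinity is zero, this is equivalent to $c^2u=\Lambda*\Phi'(u)$. We treat the more general equation
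\begin{equation}\label{eq:main}
u=K*f(u)\qquad\text{on }\R,
\end{equation}
under the following conditions.

\begin{description}
\item[Assumption] The kernel and the nonlinearity satisfy:
\begin{itemize}
\item[(K)] $K\geq0$ is even, Lipschitz continuous and log-concave, $\int_\R K=1$, and $K(x)<K(0)$ for $x\neq0$.
\item[(F)] $f\in C^1([0,\ell))$ for some $\ell\in(0,\infty]$, with $f(0)=0$, $\gamma:=f'(0)<1$ and $f'>0$ on $(0,\ell)$. Moreover, $F(\xi):=\int_0^\xi f\to\infty$ as $\xi\to\ell$.
\end{itemize}
\end{description}

For the lattice we have $K=\Lambda$ and $f=\Phi'/c^2$, so that $\gamma<1$ means $c>c_s$. The last condition in (F) is automatic if $\ell=\infty$, and it is used only in Section \ref{S:4}. By a \emph{solitary wave} of \eqref{eq:main} we mean a continuous solution $u:\R\to[0,\ell)$, $u\not\equiv0$, which tends to zero at $\pm\infty$. Existence will be governed by the function
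\[
G(\xi):=\tfrac12\xi^2-F(\xi),
\]
which is positive for small $\xi>0$.

\begin{description}
\item[Turning point criterion] The function $G$ has a zero in $(0,\ell)$, and its smallest zero $b$ in this interval is simple, that is, $f(b)>b$.
\end{description}

This is the classical condition for $-u''+u=f(u)$ to have a positive homoclinic solution \cite[Theorem 5]{BL}. It does not involve $K$. We can now state our result.

\begin{mainthm}[Classification of solitary waves]
Assume \emph{(K)} and \emph{(F)}.
\begin{enumerate}
\item Equation \eqref{eq:main} has at most one solitary wave up to translation.
\item After a translation, a solitary wave $u$ is even and satisfies $u'<0$ on $(0,\infty)$. Every bounded solution of $w=K*(f'(u)w)$ is a multiple of $u'$.
\item A solitary wave exists if and only if the turning point criterion holds.
\end{enumerate}
\end{mainthm}

The three parts are proved in Theorems \ref{thm:U}, \ref{thm:N} and \ref{thm:E}. For the lattice they give the following.

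\begin{cor}\label{cor}
Let $\Phi\in C^2([0,\ell))$ satisfy $\Phi(0)=\Phi'(0)=0$, $\Phi''>0$ on $(0,\ell)$, and $\Phi(r)\to\infty$ as $r\to\ell$. For each $c>c_s$, the lattice \eqref{eq:FPUT} has at most one positive solitary wave of speed $c$ up to translation. It has one exactly when $\frac12c^2r^2-\Phi(r)$ has a positive zero and the smallest such zero is simple. These speeds form an open set, on which the even profile is a $C^1$ function of $c$ in the supremum norm. If $\Phi'(r)/r$ is strictly increasing and unbounded, this set is $(c_s,\infty)$.
\end{cor}

For many standard potentials every supersonic solitary wave is automatically positive (Section \ref{Ss:ex}), and positive subsonic waves never exist (Remark \ref{rem:sub}). We do not treat the speed $c=c_s$, sign-changing waves for other potentials, or dynamical stability.

\medskip

Our argument has parallels with the method by which Bruell and Pei \cite{BP} prove symmetry of traveling waves for nonlocal dispersive equations; see also \cite{BEP,EW}. They replace the elliptic maximum principle by a touching lemma: a kernel that decreases away from the origin preserves, in a strict sense, the sign of a function that is odd about an axis. The axis is then moved until the wave agrees with its own mirror image.

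We compare a wave with the mirror image of a \emph{second} wave, much as in the sliding method \cite{BN}. The difference is no longer odd, and we do not know where it changes sign. We therefore apply an analogue of the touching lemma in two variables, with the diagonal as the axis of reflection. The required sign condition on the kernel then becomes log-concavity. It shows that the difference changes sign exactly once for every position of the axis, unless it vanishes identically. The sign change has opposite directions for the two extreme positions, and uniqueness follows.

The underlying spectral fact, Lemma \ref{lem:second}, is classical for compact operators and goes back to Gantmacher and Krein \cite{GK,Ka}. Albert \cite{Al} used the same class of kernels, on the Fourier side, to study solitary waves of Korteweg--de Vries type. For existence we deform the equation into a local one, an idea that Frank and Lenzmann \cite{FL} used to prove uniqueness of fractional ground states.

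\medskip

The paper is arranged as follows. Section \ref{S:2} contains the functional setting, examples, and the properties of the kernel. In Section \ref{S:3} we prove the touching lemma and deduce uniqueness and nondegeneracy. Section \ref{S:4} is concerned with existence.

\section{The convolution operator}\label{S:2}

\subsection{Functional analytic setting}

All functions are real valued. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and $C_0$ for the continuous functions on $\R$ that vanish at $\pm\infty$. The operator $Lw:=K*w$ has norm at most one on $C_0$ and on each $L^p(\R)$.

A \emph{weight} is a continuous function $V:\R\to(0,\infty)$ with $V(x)\to\gamma$ as $|x|\to\infty$. To a weight we associate the bounded self-adjoint operator
\[
S_V:=\sqrt V\,L\,\sqrt V\qquad\text{on }L^2(\R).
\]
If $w\in L^2$ solves $w=L(Vw)$, then $S_V(\sqrt Vw)=\sqrt Vw$. Since $K\in L^2$, eigenfunctions of $S_V$ with nonzero eigenvalue are continuous.

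The operator $(\sqrt V-\sqrt\gamma)L$ is a norm limit of Hilbert--Schmidt operators. Hence $S_V-\gamma L$ is compact, and the essential spectrum of $S_V$ lies in $[-\gamma,\gamma]$. Set
\[
\mu_j(V):=\inf_{\psi_1,\dots,\psi_{j-1}}\ \sup\big\{\langle S_V\psi,\psi\rangle:\ \|\psi\|=1,\ \psi\perp\psi_1,\dots,\psi_{j-1}\big\},\qquad j\geq1.
\]
By the min--max principle \cite[Theorem XIII.1]{RS}, those $\mu_j(V)$ that exceed $\gamma$ are exactly the eigenvalues of $S_V$ above $\gamma$, in decreasing order and repeated according to multiplicity. Each $\mu_j$ is continuous under uniform convergence of weights, because $S_V$ then converges in norm.

\subsection{Examples}\label{Ss:ex}

The kernels $\Lambda$, $\frac12e^{-|x|}$ and $\pi^{-1/2}e^{-x^2}$ satisfy (K).

Suppose that a potential is as in Corollary \ref{cor} on $[0,\ell)$ and that, in addition,
\begin{equation}\label{eq:onesided}
\Phi'(r)\geq c_s^2\,r\qquad\text{for }r<0.
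\end{equation}
Then every profile $u\in C_0$ of speed $c>c_s$ is nonnegative. Indeed, a negative minimum $m$ would give $c^2m\geq c_s^2m$ in the equation $c^2u=\Lambda*\Phi'(u)$.

\begin{enumerate}[a)]
\item The Hertz chain with precompression $\delta\geq0$ has $\Phi'(r)=(\delta+r)_+^p-\delta^p$ with $p>1$. The physical exponent is $p=\frac32$.
\item The cubic potential has $\Phi'(r)=r+r^2$, and the Toda lattice has $\Phi'(r)=e^r-1$.
\item The Lennard-Jones chain, with $r$ measuring compression, has $\Phi(r)=((1-r)^{-6}-1)^2$ and $\ell=1$.
\end{enumerate}

In all these cases \eqref{eq:onesided} holds, and $\Phi'(r)/r$ is strictly increasing and unbounded on $(0,\ell)$. So for every $c>c_s$ there is, up to translation, exactly one nontrivial traveling wave that vanishes at infinity, with no assumption on its sign. For the quartic potential, $\Phi'(r)=r+r^3$, there is exactly one positive and one negative wave for every $c>1$.

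Parts (1) and (2) of the Main Theorem also apply to positive localized solutions of the nonlocal diffusion equation $K*w-w+h(w)=0$, where $h\in C^1$, $h(0)=0$, $h'(0)<0$ and $h'<1$. One takes $f$ to be the inverse of $w\mapsto w-h(w)$.

\subsection{Properties of the kernel}

An even, integrable, log-concave function is nonincreasing on $[0,\infty)$ and decays exponentially. Consequently,
\begin{equation}\label{eq:Kint}
\int_\R|K'|=2K(0),\qquad \int_0^\infty|K'(t+\tau)|\,d\tau=K(t)\quad(t\geq0),\qquad \int_0^\infty z|K'(z)|\,dz=\frac12.
\end{equation}
Let $D:=\{x\in\R^2:x_1<x_2\}$, and for $x,y\in D$ set
\[
K_2(x,y):=K(x_1-y_1)K(x_2-y_2)-K(x_1-y_2)K(x_2-y_1).
\]
This is the kernel $K\otimes K$ minus its reflection in the diagonal.

\begin{lem}\label{lem:K}
If $p,q\in[a,d]$ and $p+q=a+d$, then
\begin{equation}\label{eq:lc}
K(p)K(q)\geq K(a)K(d).
\end{equation}
Moreover, $K_2\geq0$ on $D\times D$, and $K_2(x,x)>0$ for all $x\in D$.
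\end{lem}

\begin{proof}
Write $p=ta+(1-t)d$ and $q=(1-t)a+td$ with $t\in[0,1]$. Multiplying the two inequalities given by log-concavity yields \eqref{eq:lc}. The choice $a=x_1-y_2$, $d=x_2-y_1$, $p=x_1-y_1$, $q=x_2-y_2$ gives $K_2\geq0$. Finally, $K_2(x,x)=K(0)^2-K(x_2-x_1)^2>0$.
\end{proof}

\begin{lem}\label{lem:path}
There are kernels $K^\theta$, $\theta\in[0,1]$, satisfying \emph{(K)} with a common Lipschitz constant, such that $K^0=\frac12e^{-|x|}$ and $K^1=K$. Both $K^\theta$ and its derivative depend continuously on $\theta$ in $L^1((1+|x|)dx)$.
\end{lem}

\begin{proof}
For $0<\theta<1$, let $K^\theta$ be the convolution of $(1-\theta)^{-1}K^0(\cdot/(1-\theta))$ with $\theta^{-1}K(\cdot/\theta)$. It is even and has integral one. It is log-concave, because convolution preserves log-concavity \cite{Ib}. The second factor is a superposition of indicator functions of intervals $(-a,a)$, and the first is strictly decreasing in $|x|$. Hence $K^\theta$ has a strict maximum at $0$.

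One of the scales $\theta$, $1-\theta$ is at least $\frac12$. Differentiating the corresponding factor gives the uniform Lipschitz bound. In $L^1((1+|x|)dx)$, convolution is bounded and dilations are continuous. At $\theta=0$ and $\theta=1$, the undifferentiated factor acts as an approximate identity. This proves the continuity.
\end{proof}

\section{Uniqueness of solitary waves}\label{S:3}

\subsection{Regularity of solitary waves}

\begin{lem}\label{lem:decay}
If $V$ is a weight and $w\in L^\infty$ solves $w=L(Vw)$, then $w\in L^1$.
\end{lem}

\begin{proof}
Choose $\gamma'\in(\gamma,1)$ and $R$ with $V\leq\gamma'$ outside $[-R,R]$. Then $|w|\leq\gamma'L|w|+Lh$, where $h:=\mathbf 1_{[-R,R]}V|w|\in L^1$. Since $w$ is bounded, iteration gives $|w|\leq\sum_{j\geq0}(\gamma')^jL^{j+1}h\in L^1$.
\end{proof}

\begin{prop}\label{prop:reg}
A solitary wave $u$ is strictly positive and of class $C^1$. Moreover, $u,u'\in L^1\cap C_0$ and $u'=L(f'(u)u')$.
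\end{prop}

\begin{proof}
If $u(x_0)=0$, then \eqref{eq:main} forces $u=0$ near $x_0$. The zero set is thus open and closed, hence empty. Now $f(u)/u$ is a weight, and Lemma \ref{lem:decay} gives $u\in L^1$. So $f(u)\in L^1\cap C_0$ and $u'=K'*f(u)\in L^1\cap C_0$. Differentiating $f(u)$ instead of $K$ gives the last claim.
\end{proof}

\begin{remark}\label{rem:sub}\normalfont
If $\gamma>1$ and the other assumptions are kept, there is no solitary wave. Indeed, put $U=f(u)/u$. The positive function $\sqrt Uu$ is fixed by the integral operator $S_U$, so the Schur test gives $\|S_U\|\leq1$. But $S_U$ is a compact perturbation of $\gamma L$, and so $\gamma$ lies in its essential spectrum.
\end{remark}

\subsection{Uniqueness and symmetry}

We formulate the touching lemma in a way that covers both the line and the half-plane $D$.

\begin{lem}[Touching lemma]\label{lem:touch}
Let $\Omega\subset\R^d$ be open and connected. Let $T$ be a bounded self-adjoint integral operator on $L^2(\Omega)$, whose kernel $k\geq0$ is continuous and satisfies $k(x,x)>0$ on $\Omega$. Then $\sup\sigma(T)=\|T\|$. A continuous eigenfunction of $T$ with eigenvalue $\pm\|T\|$ has no zero in $\Omega$.
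\end{lem}

\begin{proof}
The first claim follows from $|\langle T\phi,\phi\rangle|\leq\langle T|\phi|,|\phi|\rangle$. If $T\phi=\pm\|T\|\phi$, the same inequality shows that $|\phi|$ maximizes the Rayleigh quotient. Hence $T|\phi|=\|T\|\,|\phi|$.

Suppose that $\phi$ has a zero. By connectedness, it has a zero $x_0$ in the closure of $\{\phi\neq0\}$. Choose a ball $B\subset\Omega$ around $x_0$ and $\delta>0$ with $k\geq\delta$ on $B\times B$. Then
\[
\|T\|\,|\phi(x)|\geq\delta\int_B|\phi|>0\qquad\text{for almost every }x\in B.
\]
This contradicts the continuity of $\phi$ at $x_0$.
\end{proof}

\begin{lem}\label{lem:first}
Let $V$ be a weight with $\mu_1(V)>\gamma$. Then $\mu_1(V)$ is a simple eigenvalue with an eigenfunction $\phi_1>0$. The restriction of $S_V$ to $\phi_1^\perp$ has norm less than $\mu_1(V)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:touch} with $\Omega=\R$, we have $\mu_1=\|S_V\|$, and eigenfunctions for $\pm\mu_1$ have no zeros. A two-dimensional eigenspace would contain a nontrivial function vanishing at the origin, so $\mu_1$ is simple. A continuous function $\phi$ without zeros satisfies $\langle S_V\phi,\phi\rangle>0$, so $-\mu_1$ is not an eigenvalue. Neither $\mu_1$ nor $-\mu_1$ belongs to the essential spectrum, and the last claim follows.
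\end{proof}

We now reflect in the diagonal.

\begin{lem}[Two-point lemma]\label{lem:second}
Let $V$ be a weight with $\mu_2(V)>\gamma$. Then $\mu_1(V)>\mu_2(V)>\mu_3(V)$. An eigenfunction for $\mu_2(V)$ has exactly one zero, and it changes sign there.
\end{lem}

\begin{proof}
Write $S=S_V$ and $Y=\phi_1^\perp$. By Lemma \ref{lem:first},
\[
0<\mu_2=\sup\sigma(S|_Y)\leq\nu:=\|S|_Y\|<\mu_1.
\]
Let $T$ be the restriction of $S\otimes S$ to the functions in $L^2(\R^2)$ that are odd under $(x_1,x_2)\mapsto(x_2,x_1)$. Identify these functions with their restrictions to $D$. Then $T$ has the kernel
\[
\sqrt{V(x_1)V(x_2)V(y_1)V(y_2)}\;K_2(x,y),\qquad x,y\in D.
\]
By Lemma \ref{lem:K}, the touching lemma applies to $T$.

The space of odd functions is the orthogonal sum of two $T$-invariant subspaces. The first consists of the functions
\[
(\phi_1\wedge\psi)(x):=\phi_1(x_1)\psi(x_2)-\phi_1(x_2)\psi(x_1),\qquad\psi\in Y,
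\]
and on it $T$ is unitarily equivalent to $\mu_1S|_Y$. The second is the odd part of $Y\otimes Y$, where $T$ has norm at most $\nu^2$. Hence $\|T\|=\mu_1\nu$, and the touching lemma gives
\[
\mu_1\nu=\sup\sigma(T)\leq\max\{\mu_1\mu_2,\nu^2\}.
\]
As $\nu^2<\mu_1\nu$, we obtain $\nu=\mu_2$ and $\|T\|=\mu_1\mu_2$.

Let $\phi_2$ be any eigenfunction for $\mu_2$. Then $\phi_1\wedge\phi_2$ is a continuous eigenfunction of $T$ with eigenvalue $\|T\|$, so it has no zero in $D$. This says that $\phi_2/\phi_1$ is injective, hence strictly monotone. Since $\phi_2\perp\phi_1$, the function $\phi_2$ takes both signs, and so it has exactly one zero. A two-dimensional eigenspace would contain a nontrivial function with $(\phi_1\wedge\phi_2)(0,1)=0$. Therefore $\mu_2$ is simple, and $\mu_3<\mu_2$.
\end{proof}

Let $u$ and $v$ be solitary waves, possibly equal. Since $K$ is even, the mirror image $v_\lambda(x):=v(2\lambda-x)$ is a solitary wave for every $\lambda\in\R$. Set
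\begin{equation}\label{eq:w}
w_\lambda:=u-v_\lambda,\qquad V_\lambda:=\int_0^1f'\big(tu+(1-t)v_\lambda\big)\,dt.
\end{equation}
Then $w_\lambda\in L^2$ and $w_\lambda=L(V_\lambda w_\lambda)$. The functions $V_\lambda$ are uniformly bounded weights, and they depend continuously on $\lambda$ in the supremum norm. In particular, $1$ is an eigenvalue of $S_{V_\lambda}$ whenever $w_\lambda\not\equiv0$. The next lemma provides the starting position for the axis.

\begin{lem}\label{lem:start}
If $|\lambda|$ is large, then $w_\lambda(0)>0>w_\lambda(2\lambda)$ and $\mu_2(V_\lambda)=1$.
\end{lem}

\begin{proof}
As $|\lambda|\to\infty$, we have $w_\lambda(0)\to u(0)>0$ and $w_\lambda(2\lambda)\to-v(0)<0$. So $1$ is an eigenvalue with a sign-changing eigenfunction, and Lemma \ref{lem:first} gives $\mu_1(V_\lambda)>1$. It suffices to show that $\mu_3(V_\lambda)<1$.

Put $U:=f(u)/u$ and $W_\lambda:=f(v_\lambda)/v_\lambda$. The positive function $\sqrt Uu$ is an eigenfunction of $S_U$ with eigenvalue $1$. It is not orthogonal to the positive eigenfunction from Lemma \ref{lem:first}. Hence $\mu_1(U)=1>\mu_2(U)$. The same holds for $W_\lambda$, and
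\[
m:=\max\{\mu_2(U),\mu_2(W_\lambda)\}<1
\]
does not depend on $\lambda$.

Fix a Lipschitz function $\vartheta$ that equals $0$ on $(-\infty,\frac12]$ and $\frac\pi2$ on $[\frac32,\infty)$. Set $\chi_1(x)=\cos\vartheta(x/\lambda)$ and $\chi_2(x)=\sin\vartheta(x/\lambda)$. Then $\chi_1^2+\chi_2^2=1$ and
\[
0\leq1-\chi_1(x)\chi_1(y)-\chi_2(x)\chi_2(y)\leq C\lambda^{-2}|x-y|^2.
\]
Since $\int z^2K(z)\,dz<\infty$, Young's inequality yields
\[
\langle S_{V_\lambda}\psi,\psi\rangle\leq\sum_{i=1}^2\langle S_{V_\lambda}\chi_i\psi,\chi_i\psi\rangle+C\lambda^{-2}\|\psi\|^2.
\]
On the support of $\chi_1$ we have $|2\lambda-x|\geq|\lambda|/2$. There $v_\lambda\to0$ uniformly, and hence $V_\lambda-U\to0$ uniformly. On the support of $\chi_2$ we have $|x|\geq|\lambda|/2$, and hence $V_\lambda-W_\lambda\to0$ uniformly.

If $\psi$ is orthogonal to $\chi_1\sqrt Uu$ and to $\chi_2\sqrt{W_\lambda}v_\lambda$, it follows that
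\[
\langle S_{V_\lambda}\psi,\psi\rangle\leq\langle S_U\chi_1\psi,\chi_1\psi\rangle+\langle S_{W_\lambda}\chi_2\psi,\chi_2\psi\rangle+o(1)\|\psi\|^2\leq(m+o(1))\|\psi\|^2.
\]
Thus $\mu_3(V_\lambda)\leq m+o(1)<1$ for large $|\lambda|$.
\end{proof}

\begin{thm}[Uniqueness of solitary waves]\label{thm:U}
Every solitary wave is symmetric about some point, and any two solitary waves are translates of each other.
\end{thm}

\begin{proof}
With the notation \eqref{eq:w}, let $J:=\{\lambda:w_\lambda\not\equiv0\}$. Since $v$ is not periodic, $J$ omits at most one point. We claim that
\begin{equation}\label{eq:mu2}
\mu_2(V_\lambda)=1\qquad\text{for all }\lambda\in J.
\end{equation}
The set of $\lambda\in J$ with this property is closed in $J$ by continuity. If $\lambda$ belongs to it, then $\mu_1(V_\lambda)>1>\mu_3(V_\lambda)$ by Lemma \ref{lem:second}. These inequalities persist for nearby $\lambda'\in J$. As $1$ is an eigenvalue of $S_{V_{\lambda'}}$, it must equal $\mu_2(V_{\lambda'})$. So the set is also open. Each component of $J$ is unbounded and therefore meets the set, by Lemma \ref{lem:start}. This proves \eqref{eq:mu2}.

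By Lemma \ref{lem:second}, $w_\lambda$ changes sign exactly once for each $\lambda\in J$. Hence $J$ is the disjoint union of the open sets
\[
J_\pm:=\{\lambda:\ \pm w_\lambda(x_1)>0>\pm w_\lambda(x_2)\text{ for some }x_1<x_2\}.
\]
By Lemma \ref{lem:start}, $J_+$ contains all large positive $\lambda$, and $J_-$ contains all large negative $\lambda$. Since $\R$ is connected, $J\neq\R$. In other words, $u=v(2\lambda_0-\cdot)$ for some $\lambda_0$.

Taking $v=u$ shows that every solitary wave is symmetric. A mirror image of $v$ is then a translate of $v$, which completes the proof.
\end{proof}

\subsection{Nondegeneracy}

\begin{thm}[Nondegeneracy of solitary waves]\label{thm:N}
Let $u$ be an even solitary wave and $V:=f'(u)$. Then $u'<0$ on $(0,\infty)$, and every bounded solution of $w=L(Vw)$ is a multiple of $u'$. The operator $S_V$ has exactly one eigenvalue greater than $1$, and this eigenvalue is simple.
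\end{thm}

\begin{proof}
Take $v=u$ in \eqref{eq:w}. Then $J=\R\setminus\{0\}$ and $V_0=V$. Letting $\lambda\to0$ in \eqref{eq:mu2} gives $\mu_2(V)=1$. By Lemma \ref{lem:second}, we have $\mu_1(V)>1>\mu_3(V)$.

By Proposition \ref{prop:reg}, the eigenspace for the eigenvalue $1$ is spanned by $\sqrt Vu'$. So $u'$ has exactly one zero, namely the origin. Since $u>0$ decays, $u'<0$ on $(0,\infty)$. Finally, a bounded solution $w$ belongs to $L^2$ by Lemma \ref{lem:decay}, so $\sqrt Vw$ lies in this eigenspace.
\end{proof}

\begin{prop}\label{prop:IFT}
Let $u$ be an even solitary wave. For every even $\widetilde K\geq0$ sufficiently close to $K$ in $L^1$, the equation $\tilde u=\widetilde K*f(\tilde u)$ has an even solitary wave near $u$ in $C_0$. It is given by a $C^1$ function of $\widetilde K$.
\end{prop}

\begin{proof}
Extend $f$ by $f(\xi)=\gamma\xi$ for $\xi<0$. The map $(\widetilde K,\tilde u)\mapsto\tilde u-\widetilde K*f(\tilde u)$ is $C^1$ near $(K,u)$ on the even functions of $L^1\times C_0$. Its derivative with respect to $\tilde u$ at $(K,u)$ is
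\[
I-LV=(I-\gamma L)-L(V-\gamma),\qquad V=f'(u).
\]
The first operator on the right is invertible, and the second is compact by the Arzel\`a--Ascoli theorem. Since $u'$ is odd, Theorem \ref{thm:N} shows that $I-LV$ is injective on even functions. It is therefore invertible on them, and the implicit function theorem provides $\tilde u$.

If $\tilde u$ had a negative minimum $m$, the equation would give $m\geq\gamma\|\widetilde K\|_{L^1}m$. This is impossible, because $\gamma\|\widetilde K\|_{L^1}<1$ for $\widetilde K$ close to $K$.
\end{proof}

\section{Existence of solitary waves}\label{S:4}

\subsection{A priori estimates}

In this subsection $u$ is an even solitary wave, $g:=f(u)$ and $M:=u(0)$. By Theorem \ref{thm:N}, $g'<0$ on $(0,\infty)$. We set
\[
E(\xi):=G(\xi)-\tfrac12\big(f(\xi)-\xi\big)^2.
\]
The first identity below is a spatial conservation law; see \cite{BS} for identities of this kind.

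\begin{lem}\label{lem:H}
For all $x\in\R$,
\begin{align}
F(u(x))&=\int_0^\infty\!\!\int_0^\infty|K'(t+\tau)|\,g(x-t)\,g(x+\tau)\,dt\,d\tau,\label{eq:H1}\\
E(u(x))&=\int_0^\infty\!\!\int_0^\infty|K'(t+\tau)|\,\big(g(x-t)-g(x)\big)\big(g(x)-g(x+\tau)\big)\,dt\,d\tau.\label{eq:H2}
\end{align}
\end{lem}

\begin{proof}
The right-hand side of \eqref{eq:H1} is $Q(x):=-\iint_{y<x<z}K'(z-y)g(y)g(z)\,dy\,dz$, which converges by \eqref{eq:Kint}. Since $K'$ is odd,
\[
Q'(x)=g(x)\Big(-\int_x^\infty K'(z-x)g(z)\,dz+\int_{-\infty}^xK'(x-y)g(y)\,dy\Big)=g(x)u'(x).
\]
Both $Q$ and $F(u)$ vanish at infinity, so they are equal. By \eqref{eq:Kint} and \eqref{eq:main}, expanding the product in \eqref{eq:H2} gives $gu-Q-\frac12g^2$. This equals $E(u)$.
\end{proof}

\begin{lem}\label{lem:apriori}
The following statements hold.
\begin{enumerate}[a)]
\item $f(M)>M$ and $E(M)<0$.
\item If $0<\xi<M$ and $f(\xi)=\xi$, then $G(\xi)>0$.
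\item If $0<b<M$ and $G(b)=0$, then $F(M)\leq\Big(\dfrac32+\dfrac{\|K'\|_\infty}{4K(0)^2}\Big)f(b)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $g$ has a strict maximum at $0$, part a) follows from \eqref{eq:main} and \eqref{eq:H2} at $x=0$.

For the other parts fix $x>0$, write $\beta:=g(x)$, and define for $t,\tau\geq0$
\[
h(t):=g(x-t)-\beta,\qquad q(\tau):=\beta-g(x+\tau),\qquad\rho(\tau):=\int_0^\infty K(t+\tau)h(t)\,dt.
\]
The function $h$ is positive on $(0,2x)$ and negative on $(2x,\infty)$. The function $q$ is bounded, with $q(0)=0$ and $q'>0$. By \eqref{eq:H2} and an integration by parts,
\begin{equation}\label{eq:Erho}
E(u(x))=-\int_0^\infty\rho'q\,d\tau=\int_0^\infty\rho\,q'\,d\tau.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\rho(0)>0\quad\Longrightarrow\quad E(u(x))>0.
\end{equation}
By \eqref{eq:lc}, the difference $K(t+\tau)K(2x)-K(t)K(2x+\tau)$ is nonnegative for $t<2x$ and nonpositive for $t>2x$. Multiplying by $h(t)$ and integrating gives
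\[
K(2x)\rho(\tau)\geq K(2x+\tau)\rho(0).
\]
Thus $\rho(0)>0$ implies $\rho\geq0$ if $K(2x)>0$. If $K(2x)=0$, then $\rho\geq0$ as well, because only $t<2x$ contributes to the integral. Since $\rho$ is continuous, \eqref{eq:claim} follows from \eqref{eq:Erho}.

For b), choose $x>0$ with $u(x)=\xi$. Then $\beta=\xi$, and \eqref{eq:main} reads $\rho(0)=\int_0^\infty Kq\,d\tau>0$. Hence $G(\xi)=E(\xi)>0$.

For c), choose $x>0$ with $u(x)=b$. Then $\beta=f(b)$ and $E(b)\leq0$, so $\rho(0)\leq0$ by \eqref{eq:claim}. As $h\geq-\beta$, this gives
\[
0<\int_0^xKh\,dt\leq\int_0^{2x}Kh\,dt\leq\beta\int_x^\infty K\,dt\leq\frac{\beta K(x)}{2K(0)}.
\]
In the last step we integrated the inequality $K(0)K(x+t)\leq K(x)K(t)$, which is a case of \eqref{eq:lc}. In particular $K(x)>0$. Since $K\geq K(x)$ on $(0,x)$, the function $\eta:=(g-\beta)_+$ satisfies
\[
\int_0^\infty\eta\,dt=\int_0^xh\,dt\leq\frac{\beta}{2K(0)}.
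\]
Inserting $g\leq\beta+\eta$ into \eqref{eq:H1} at the origin, we find
\[
F(M)\leq\frac{\beta^2}2+2\beta K(0)\int_0^\infty\eta\,dt+\|K'\|_\infty\Big(\int_0^\infty\eta\,dt\Big)^2,
\]
and c) follows.
\end{proof}

\subsection{The turning point criterion}

\begin{thm}[Existence of solitary waves]\label{thm:E}
Equation \eqref{eq:main} has a solitary wave if and only if the turning point criterion holds.
\end{thm}

\begin{proof}
\emph{Necessity.} Let $u$ be an even solitary wave. By Lemma \ref{lem:apriori} a), we have $m:=\min\{f(M),\ell\}>M$. On $[M,m)$,
\[
G'(\xi)\leq\xi-f(M)<0.
\]
If $f(M)<\ell$, integration gives $G(f(M))\leq E(M)<0$. Otherwise $m=\ell<\infty$, and $G(\xi)\to-\infty$ as $\xi\to m$. In both cases $G$ has a smallest positive zero $b<m$, and $G'(b)\leq0$. If $b\geq M$, then $G'(b)<0$ by the above. If $b<M$, then Lemma \ref{lem:apriori} b) excludes $G'(b)=0$.

\emph{Sufficiency.} Assume the criterion. Take the kernels $K^\theta$ from Lemma \ref{lem:path}, and let $\Theta$ be the set of $\theta\in[0,1]$ for which $u=K^\theta*f(u)$ has a solitary wave.

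For $\theta=0$ the equation is $-u''+u=f(u)$. Its solution with $u(0)=b$ and $u'(0)=0$ satisfies $(u')^2=2G(u)$. We have $G>0$ on $(0,b)$, $G'(b)<0$, and $G(\xi)=O(\xi^2)$ at $0$. So this solution is a solitary wave, and $0\in\Theta$. By Theorem \ref{thm:U} and Proposition \ref{prop:IFT}, $\Theta$ is open in $[0,1]$. It remains to show that $\Theta$ is closed.

Let $\theta_k\in\Theta$ converge to $\theta$, and let $u_k$ be the corresponding even waves. The numbers $K^{\theta_k}(0)=\frac12\|(K^{\theta_k})'\|_{L^1}$ converge to $K^\theta(0)>0$. By Lemma \ref{lem:apriori} c), either $u_k(0)\leq b$, or $F(u_k(0))$ is bounded independently of $k$. Since $F\to\infty$ at $\ell$, the $u_k$ take values in a fixed compact subinterval of $[0,\ell)$. Their derivatives $(K^{\theta_k})'*f(u_k)$ are then uniformly bounded.

A subsequence therefore converges locally uniformly to an even solution $u\geq0$ of $u=K^\theta*f(u)$, which is nonincreasing on $(0,\infty)$. We have $f(u_k(0))>u_k(0)$, whereas $f(\xi)<\xi$ for small $\xi>0$. Hence $u(0)>0$.

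Let $\sigma:=\lim_{x\to\infty}u(x)$. The equation gives $f(\sigma)=\sigma$. By the weighted continuity in Lemma \ref{lem:path}, identity \eqref{eq:H1} passes to the limit $k\to\infty$. Letting $x\to\infty$ in it gives $F(\sigma)=\frac12f(\sigma)^2$. Thus $G(\sigma)=G'(\sigma)=0$.

Suppose that $\sigma>0$. Since $b$ is the smallest positive zero of $G$ and is simple, we have $\sigma>b$. Then $G$ attains a negative minimum over $[b,\sigma]$ at some $\xi\in(b,\sigma)$, and $f(\xi)=\xi$. But $\xi<u_k(0)$ for large $k$, which contradicts Lemma \ref{lem:apriori} b). Hence $\sigma=0$ and $\theta\in\Theta$. We conclude that $\Theta=[0,1]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply the Main Theorem with $K=\Lambda$ and $f=\Phi'/c^2$. Changing the speed to $\tilde c$ amounts to replacing $K$ by $(c/\tilde c)^2K$. Openness and the $C^1$ dependence therefore follow from Proposition \ref{prop:IFT} and uniqueness.

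If $\Phi'(r)/r$ is strictly increasing and unbounded, then for each $c>c_s$ the function $G'$ has exactly one positive zero, and $G\to-\infty$ at $\ell$. Hence $G$ has exactly one positive zero, and this zero is simple.
\end{proof}

\end{document}
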